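\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ee}{\varepsilon}

\begin{document}

\title[Gowers uniformity in progressions]{Gowers uniformity of multiplicative functions in progressions, and beyond the $x^{1/2}$-barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Granville and Shao proved a Bombieri--Vinogradov theorem for multiplicative functions and took it past $x^{1/2}$ for one fixed residue class. They guessed that, below $x^{1/2}$, it also holds for Gowers norms. We prove this as part of a structure theorem for all $1$-bounded multiplicative functions. Our main result extends the structure theorem to moduli up to $x^{1/2+\delta}$ for completely multiplicative functions supported on $x^\delta$-smooth numbers. It holds in all reduced classes at once, with no condition on how the moduli factor.
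\end{abstract}

\maketitle

\section{Formulating a higher order Bombieri--Vinogradov theorem}

A theorem of Bombieri--Vinogradov type says that
\[
\Delta(f,x;q,a):=\sum_{\substack{n\le x\\ n\equiv a\ (q)}}f(n)-\frac1{\varphi(q)}\sum_{\substack{n\le x\\ (n,q)=1}}f(n)
\]
is small for every reduced class $a$ and almost every $q\sim Q$, that is, $Q<q\le2Q$. Granville and Shao \cite{GS} proved one for a wide class of $1$-bounded multiplicative functions. Under a Siegel--Walfisz criterion they showed that
\[
\sum_{q\sim Q}\max_{(a,q)=1}|\Delta(f,x;q,a)|\ll\frac{x}{(\log x)^{1-\ee}}\qquad(Q\le x^{1/2-\ee}).
\]
This concerns only the mean of $f$ on a progression. To count linear patterns inside the progression one needs Gowers norms, so we study
\[
\mathcal U_k(f,x;Q):=\frac1Q\sum_{q\sim Q}\ \max_{\substack{0\le a<q\\ (a,q)=1}}\|f(q\cdot+a)\|_{U^k(x/q)},\qquad k\ge2.
\]
Shao \cite{Sh} showed that this is $o(1)$ for the M\"obius and Liouville functions when $Q\le x^{1/2-\ee}$. For the primes, Shao and Ter\"av\"ainen \cite{ST} reached $x^{1/4-\ee}$. Shao's argument needs a Bombieri--Vinogradov estimate that saves every power of $\log x$, and general $f$ have none. For this reason \cite[Section 9]{GS} treats only certain smooth-supported $f$, and ends with the guess that the restriction is unnecessary. The guess is correct.

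\begin{corollary}\label{guess}
Let $f$ be a $1$-bounded multiplicative function such that $\sum_{n\le x,\,n\equiv a\,(q)}f(n)=o(x)$ for each fixed pair of coprime integers $a,q$. If $x^{1/2}/Q$ grows faster than every power of $\log x$, then $\mathcal U_k(f,x;Q)=o(1)$ for each $k$.
\end{corollary}

Under the Siegel--Walfisz criterion the hypothesis says only that the main terms in $\Delta$ are $o(x)$. The example $f=1$ shows that this has to be assumed.

\subsection{Taking the periodic part into account}
No hypothesis is needed if we subtract a local average of $f$. Let $W$ be a large integer, put $N=W!$, and define
\[
f_W(c,t):=\frac{WN}{t}\sum_{\substack{t<n\le(1+1/W)t\\ n\equiv c\ (N)}}f(n),\qquad f_W(n):=f_W(n,n).
\]
Then $|f_W(n)|\le1$, and $f_W$ varies slowly along each class modulo $N$. It does not depend on $q$ or $a$.

\begin{theorem}\label{below}
Fix $k\ge2$ and $\ee>0$. Let $W\ge W_0(k,\ee)$ and $x\ge x_0(k,\ee,W)$. For every $1$-bounded multiplicative $f$ and every $\frac12\le Q\le x^{1/2}/(\log x)^W$,
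\begin{equation}\label{main}
\mathcal U_k(f-f_W,x;Q)\le\ee.
\end{equation}
\end{theorem}

The case $q=1$ is a form of the structure theorem of Frantzikinakis and Host \cite{FH}.

\subsection{Smooth support, and moduli beyond $x^{1/2}$}
Results in the literature that pass $x^{1/2}$ for such general sequences restrict either the class or the modulus. For a fixed class, the exponent $20/39$ of Green \cite{Gr} and of \cite{GS} was raised to $17/33$ in \cite{FR}. It is $3/5$ for smooth-supported $f$ \cite{DGS} and $5/8$ for smooth numbers \cite{Pa}, and the recent determinant method goes much further for certain sums (see \cite[Theorem 12]{Hu}). When the class may vary with the modulus, the known results for primes need moduli with factors of prescribed sizes (see \cite{Ma}). All these results concern means, and we know of no published analogue for Gowers norms.

Our main theorem restricts neither the class nor the modulus, and holds for Gowers norms of every order.

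\begin{theorem}\label{beyond}
For each $k\ge2$ there is $\delta=\delta(k)>0$ with the following property. Fix $\ee>0$, and let $W\ge W_0(k,\ee)$ and $x\ge x_0(k,\ee,W)$. If $f$ is $1$-bounded, completely multiplicative and supported on $x^\delta$-smooth integers, then \eqref{main} holds for all $\frac12\le Q\le x^{1/2+\delta}$.
\end{theorem}

Since $\delta$ does not depend on $\ee$, the support of $f$ can have a fixed positive density.

\begin{corollary}\label{smooth}
Fix $k\ge2$ and $u\ge1/\delta(k)$. Let $S$ be the set of $x^{1/u}$-smooth numbers, and let $\rho$ be Dickman's function. For $Q\le x^{1/2+\delta(k)}$ we have
\[
\mathcal U_k(\1_S-\rho(u),x;Q)=o(1).
\]
Hence, for almost all $q\sim Q$ and every reduced class modulo $q$, a proportion $\rho(u)^{k+1}+o(1)$ of the $(k+1)$-term progressions in that class up to $x$ lie in $S$.
\end{corollary}

\subsection{The method, and its limitations}
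Theorem \ref{below} is proved by Shao's method, with its logarithmic losses removed.

For Theorem \ref{beyond} we write $n=vm$, with $m$ slightly larger than $q$. One bad class $a$ then gives many very short progressions $m\equiv a\bar v\pmod q$, of length $L$ say, on which a multiplicative function $\beta$ is not uniform. At $Q=x^{1/2}$ they make up a proportion $1/L$ of all such progressions, which is exactly what a variance estimate cannot exclude.

We therefore split $\beta$ in two. One part has polynomially small Gowers norms, and a third moment shows that it is badly behaved on a proportion only about $1/L^2$ of the progressions. The other part has few Fourier coefficients, so by Weil's bound it cannot tell the classes $a\bar v$ from random ones, whatever $a$ is. The splitting is proved by degree lowering, in the spirit of Peluse and Prendiville \cite{PP}.

We save only $o(1)$, the number $\delta(k)$ is very small, and we prove nothing for the primes. Nor can we drop smoothness from Theorem \ref{beyond}. For general $f$ the values at large primes lead to a problem of Kakeya type (compare \cite{Gr}).

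\subsection*{Notation}
We write $[X]=\Z\cap[1,X]$, $e(t)=e^{2\pi it}$ and $\widehat g(\theta)=\sum_ng(n)e(-\theta n)$. The largest and smallest prime factors of $n$ are $P^+(n)$ and $P^-(n)$. Let $\mathcal C$ denote complex conjugation. For $h\in\Z^s$ put
\[
\partial_hg(n)=\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}g(n+\omega\cdot h),\qquad
\langle F;g\rangle_s=\sum_{n,h}F(n)\prod_{\omega\ne0}\mathcal C^{|\omega|}g(n+\omega\cdot h).
\]
Then $\|g\|_s^{2^s}=\langle g;g\rangle_s$ and $\|g\|_{U^s(X)}=\|g\1_{[X]}\|_s/\|\1_{[X]}\|_s$. For $s\ge2$ these norms are unchanged when $g$ is multiplied by $e(\theta n)$. Throughout, $x$ is large in terms of all fixed parameters, including $W$.

\section{Estimates for nilsequences and Gowers norms}

Besides the Gowers--Cauchy--Schwarz inequality we use the \emph{box inequality}. If $B_1,\dots,B_J$ are $1$-bounded functions of $u=(u_1,\dots,u_J)$ in a finite product set, and $B_i$ does not depend on $u_i$, then
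\begin{equation}\label{box}
\Big|\E_u\Psi(u)\prod_iB_i(u)\Big|^{2^J}\le\E_{u^0,u^1}\prod_{\tau\in\{0,1\}^J}\mathcal C^{|\tau|}\Psi(u_1^{\tau_1},\dots,u_J^{\tau_J}).
\end{equation}

For nilsequences $\psi(m)=F(g(m)\Gamma)$ we follow \cite{GT1}. Degrees and dimensions are bounded, and implied constants may depend on them. \emph{Complexity at most $B$} means that the Mal'cev basis is $B$-rational, $|F|\le1$ and $\|F\|_{\rm Lip}\le B$. We call $\psi$ \emph{$\eta$-minor on $[X]$} if $\int F=0$ and $(g(m)\Gamma)_{m\in[X]}$ is totally $\eta$-equidistributed.

By the inverse theorem \cite{GTZ}, a bounded function with $U^k(X)$ norm at least $\ee$ has correlation $\gg_{k,\ee}1$ with a nilsequence of degree $k-1$ and of dimension and complexity $O_{k,\ee}(1)$. Conversely, such a correlation on a subinterval of $[X]$ forces the norm to be $\gg1$. This is \cite[Corollary 11.6]{GT3}, after smoothing the cutoff and expanding it in a Fourier series.

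\begin{lemma}[Green and Tao]\label{nil}
(a) Suppose that the basis is $1/\eta$-rational and that $(g(m)\Gamma)_{m\in[X]}$ is not totally $\eta$-equidistributed, where $\eta<1/2$. Then there is a nontrivial horizontal character $\xi$ with $|\xi|\le\eta^{-O(1)}$ such that $\xi\circ g(m)=\sum_i\alpha_im^i$ has $\|\alpha_i\|\le\eta^{-O(1)}X^{-i}$ for $i\ge1$. Conversely, such a character rules out total $\eta^{O(1)}$-equidistribution.

(b) Let $\psi$ have complexity at most $B_0$, let $A,B_0\ge2$, and let $X$ exceed a large power of $B_0$, depending on $A$. There is an integer $B_0\le B\le B_0^{O_A(1)}$ and a partition of $[X]$ into progressions, with difference at most $B$ and size at least $XB^{-O(1)}$, on each of which
\[
\psi=c+2\psi'+O(1/B).
\]
Here $c$ is a constant with $|c|\le1$, and $\psi'$ has complexity $B^{O(1)}$ and is $B^{-A}$-minor on $[X]$. The exponents $O(1)$ do not depend on $A$.
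\end{lemma}

Part (a) is \cite[Theorem 2.9]{GT1} in the form given in \cite[Section 2]{ST}. For the converse, test against $e(\xi)$ on a short initial interval. Part (b) is deduced from \cite[Theorem 1.19]{GT1} in \cite[Section 2]{GT2}.

\begin{lemma}\label{dio}
For $j\ge1$ there is $C$ such that the following holds when $\eta<1/2$ and $\tau\le\eta^C$. Suppose that either
\begin{itemize}
\item[(a)] $\|\alpha n^j\|\le\tau$ for at least $\eta Y$ integers $n\in[Y]$; or
\item[(b)] $Y\ge\eta^{-C}$ and $\|\alpha p^j+\alpha'\|\le\tau$ for a proportion at least $\eta$ of the primes $p\sim Y$.
\end{itemize}
Then $\|r\alpha\|\le\eta^{-C}\tau Y^{-j}$ for some integer $1\le r\le\eta^{-C}$.
\end{lemma}

\begin{proof}
For $j=1$, (a) is Vinogradov's lemma \cite[Lemma 3.2]{GT1}. In general take $t$ large in terms of $j$. An integer has $O(Y^{t-j})$ representations as a sum of $t$ $j$th powers from $[Y]$, and $O(Y^{t-j}(\log Y)^{-t})$ using primes $p\sim Y$ \cite{Hua}. So the $t$-fold sums of the given powers take at least $\eta^{O(1)}Y^j$ values. In case (b), subtract the least of these from the others to remove $\alpha'$. Now apply Vinogradov's lemma.
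\end{proof}

Lastly we need a concatenation theorem. For multisets $P_1,\dots,P_d$ of integers and $g$ on $\Z/p\Z$, put $\|g\|_{(P_i)}^{2^d}=\E_n\E_{h_i\in P_i-P_i}\partial_hg(n)$. If $P=\{aj:|j|\le J\}$, let $\eta P=\{aj:|j|\le\eta J\}$.

\begin{lemma}[{Tao and Ziegler \cite[Theorem 1.24]{TZ}}]\label{concat}
Let $P_{z,1},\dots,P_{z,d}$ be such progressions, with $z$ in a finite set, and let $|g|\le1$. If $\E_{z,z'}\|g\|_{(\eta P_{z,i}+\eta P_{z',j})_{i,j\le d}}\le\eta$, then $\E_z\|g\|_{(P_{z,i})_{i\le d}}\le c_d(\eta)$, where $c_d(\eta)\to0$ as $\eta\to0$.
\end{lemma}

\section{Moduli up to $x^{1/2}$}

In this section $f$ and $Q$ are as in Theorem \ref{below}. Put $Y=(\log x)^3$ and $Z=(\log x)^W$, so that $x/Q^2\ge Z^2$. The integers $a_q$ are always coprime to $q$.

\subsection{Using K\'atai's criterion}
We begin with a version of the criterion in \cite{Ka}.

\begin{lemma}\label{katai}
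Let $F=\sum_{q\sim Q}F_q$, where $F_q$ is supported on $[4x]$ and
$|F_q(n)|\le\1_{n\equiv a_q\,(q)}+(e_q/q)\1_{n\equiv a_q\,(e_q)}$ for some $e_q\mid q$. Put
\[
\mathcal B(P)=\frac Px\,\E_{p,p'\sim P}\Big|\sum_nF(pn)\overline{F(p'n)}\Big|,
\]
the average being over primes. Then
\[
\sum_nf(n)F(n)\ll x(\log W)^{-1/2}+x\max_{Y\le P\le Z}\mathcal B(P)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\nu(n)$ count the primes in $(Y,Z]$ that divide $n$, and put $\mathcal L=\sum_{Y<p\le Z}1/p\asymp\log W$. The primes dividing a given $e\le2Q$ contribute $o(1)$ to $\mathcal L$. Computing the variance of $\nu$ therefore shows that $|\nu-\mathcal L|$ has mean $O(\sqrt{\mathcal L})$ on each reduced class modulo $e$ in $[4x]$. Multiples of $p^2$ are negligible, and so
\[
\sum_nf(n)F(n)=\frac1{\mathcal L}\sum_{Y<p\le Z}f(p)\sum_nf(n)F(pn)+O\Big(\frac x{\sqrt{\mathcal L}}\Big).
\]
By Cauchy--Schwarz in $n$, the primes $p\sim P$ contribute $O(x\mathcal B(P)^{1/2}/\log P)$ to the double sum. Now sum over dyadic $P$.
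\end{proof}

The next estimate is taken from the proof of the bilinear bound in \cite{GS}.

\begin{lemma}\label{gcd}
For each pair $q,q'\sim Q$ let $e$ be a divisor of $d=(q,q')$. If $Y\le P\le Z$ and $D\ge1$, then
\[
\frac1{Q^2}\sum_{\substack{q,q'\sim Q\\ d>D}}e\ \E_{p,p'\sim P}\1_{p'a_q\equiv pa_{q'}\,(e)}\ll\frac1D+\frac1{\log x}.
\]
\end{lemma}

\begin{proof}
Given $p$, the prime $p'$ lies in one class modulo $e$. If $e\le\sqrt P$, the summand is $O(d/\varphi(d))$ by Brun--Titchmarsh. Otherwise $d>\sqrt P$, and the summand is trivially $O((P+d)\log P/P)$. Each $d$ comes from $O(Q^2/d^2)$ pairs, and we sum over $d$.
\end{proof}

\subsection{The major arcs}

\begin{proposition}\label{major}
Let $r\le\sqrt W$ and $0\le a_q<q$, and let $I_q\subset[x/q]$ be progressions with difference $r$. Then
\[
\sum_{q\sim Q}\Big|\sum_{m\in I_q}(f-f_W)(qm+a_q)\Big|\ll x(\log W)^{-1/2}.
\]
\end{proposition}

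\begin{proof}
The integers $qm+a_q$ are those in an interval $H_q\subset[1,2x]$ that lie in some class $b_q$ modulo $qr$. Put $q^*=(qr,N)$, and split this class according to the residue $c$ modulo $N$. The function $t\mapsto f_W(c,t)$ has variation $O_W(\log x)$ on $[1,2x]$, and
\[
\int_{H_q}f_W(c,t)\,dt=N\sum_{n\in H_q,\ n\equiv c\,(N)}f(n)+O(x/W).
\]
So the inner sum in the proposition is $\sum_{n\in H_q}f(n)\phi_q(n)+O(x/Wq)$, where
\[
\phi_q(n)=\1_{n\equiv b_q\,(qr)}-\frac{q^*}{qr}\1_{n\equiv b_q\,(q^*)}
=\frac1{qr}\sum_{\substack{\theta\bmod1\\ qr\theta\equiv0,\ N\theta\not\equiv0}}e(\theta(n-b_q)).
\]
We apply Lemma \ref{katai} with $F_q$ a unimodular multiple of $\1_{H_q}\phi_q$.

The sum of $\phi_q(pn)\phi_{q'}(p'n)$ over an interval is its length times the mean value, plus $O(1)$. These errors add $O(PQ^2/x)$ to $\mathcal B(P)$. If $p\mid q$ then $|\phi_q(pn)|\le N/Q$, so the terms with $p\mid q$ or $p'\mid q'$ add $O(N/P)$. For the other terms, with $d=(q,q')$, the mean value is
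\[
\frac1{qq'r^2}\Big(dr\,\1_{p'b_q\equiv pb_{q'}\,(dr)}-(dr,N)\,\1_{p'b_q\equiv pb_{q'}\,((dr,N))}\Big).
\]
This vanishes for $d\le\sqrt W$, since then $dr\mid N$. Lemma \ref{gcd} with $e=d$ and with $e=(d,N)$ now gives $\mathcal B(P)\ll W^{-1/2}$.
\end{proof}

\subsection{The minor arcs}
Shao's minor arc estimate \cite{Sh} requires $\eta$ to be a negative power of $\log x$. We need it for fixed $\eta$.

\begin{proposition}\label{minor}
There is a constant $C$ with the following property. Let $0<\eta<1/2$, $W\ge W_0(\eta)$ and $0\le a_q\le2x$. For $q$ in a subset of $(Q,2Q]$, let $I_q\subset[x/q]$ be a progression, and let $\psi_q$ have complexity at most $1/\eta$ and be $\eta^C$-minor on $[x/q]$. Then
\[
\sum_q\Big|\sum_{m\in I_q}f(qm+a_q)\psi_q(m)\Big|\ll\eta x.
\]
\end{proposition}

\begin{proof}
Let $F_q(qm+a_q)$ be a suitable unimodular multiple of $\1_{I_q}(m)\psi_q(m)$, and let $F_q$ vanish elsewhere. By Lemma \ref{katai} it is enough to show that $\mathcal B(P)\le\eta^2$. Suppose not, and put $J=x/PQ^2\ge Z$. Below, ``many'' means a proportion at least $\eta^{O(1)}$.

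Let $d=(q,q')$. The sum $S=\sum_nF_q(pn)\overline{F_{q'}(p'n)}$ vanishes unless $p\nmid q$, $p'\nmid q'$ and $p'a_q\equiv pa_{q'}\pmod d$. In that case $n$ lies in one class modulo $[q,q']$, so $S\ll dJ$. By Lemma \ref{gcd}, many quadruples $(p,p',q,q')$ have $d\ll\eta^{-2}$ and $|S|\ge\eta^{O(1)}J$. For these,
\[
|S|=\Big|\sum_j\psi_q(u+pq'j/d)\,\overline{\psi_{q'}(u'+p'qj/d)}\Big|,
\]
where $u,u'\ll x/Q$ and $j$ runs over a progression in $[O(dJ)]$.

Apply Lemma \ref{nil}(a) on the product of the two nilmanifolds. We get horizontal characters $\xi,\xi'$, not both trivial. By symmetry and pigeonholing we may assume that $\xi$ is nontrivial, and that $d$ and the integer vectors defining $\xi,\xi'$ are the same for many quadruples. Write $\xi\circ g_q(m)=\sum_l\alpha_{q,l}m^l$ and $\xi'\circ g_{q'}(m)=\sum_l\alpha'_{q',l}m^l$. Then for $i\ge1$,
\begin{equation}\label{coef}
\Big\|\Big(\frac{pq'}d\Big)^i\sum_{l\ge i}\binom li\alpha_{q,l}u^{l-i}+\Big(\frac{p'q}d\Big)^i\sum_{l\ge i}\binom li\alpha'_{q',l}u'^{\,l-i}\Big\|\le\frac{\eta^{-O(1)}}{J^i}.
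\end{equation}

We show by downward induction on $i$ that, for some $1\le r\le\eta^{-O(1)}$ and many of these quadruples,
\begin{equation}\label{ind}
\|r\alpha_{q,l}\|,\ \|r\alpha'_{q',l}\|\le\eta^{-O(1)}(x/Q)^{-l}\qquad(l\ge i).
\end{equation}
Assume this for $l>i$, and multiply \eqref{coef} by $r$. The terms with $l>i$ are then within $\eta^{-O(1)}J^{-i}$ of integers. Hence
\[
\|r\alpha_{q,i}(q'/d)^ip^i+r\alpha'_{q',i}(q/d)^ip'^{\,i}\|\le\eta^{-O(1)}J^{-i}.
\]
Keep the triples $(p',q,q')$ that occur with many $p$. By Lemma \ref{dio}(b), and pigeonholing on the new multiplier, we get $\|r\alpha_{q,i}(q'/d)^i\|\le\eta^{-O(1)}(JP)^{-i}$ with $r$ replaced by a multiple. Next keep the $q$ that occur with many $q'$, and apply Lemma \ref{dio}(a). Since $JPQ=x/Q$, this gives \eqref{ind} for $\alpha_{q,i}$. The same two steps on the remaining quadruples deal with $\alpha'_{q',i}$.

At $i=1$, the character $r\xi$ shows that some $\psi_q$ is not $\eta^{O(1)}$-minor. This is a contradiction when $C$ is large.
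\end{proof}

\subsection{Deduction of Theorem \ref{below} and Corollary \ref{guess}}

\begin{proof}[Proof of Theorem \ref{below}]
Put $h=f-f_W$ and suppose that \eqref{main} fails. By the inverse theorem there are $a_q$ and $\psi_q$ with
\begin{equation}\label{corr}
\Big|\sum_{m\le x/q}h(qm+a_q)\psi_q(m)\Big|\ge\ee_1\frac xq\quad\text{for at least $\ee_1Q$ moduli }q\sim Q.
\end{equation}
Here $\ee_1>0$ and the bounds for the dimension and complexity of $\psi_q$ depend only on $k$ and $\ee$.

Apply Lemma \ref{nil}(b) with $B_0$ large in terms of these. For each $q$ choose a piece $I_q$ on which the correlation persists. Since $\sum B^{-2}$ converges, we may pigeonhole on $B$ and on the difference at a cost of $B^{O(1)}$. This gives
\[
\sum_q\Big|\sum_{m\in I_q}h(qm+a_q)\Big|+\sum_q\Big|\sum_{m\in I_q}h(qm+a_q)\psi'_q(m)\Big|\ge B^{-C_1}x,
\]
where $C_1$ does not depend on $A$. Put $\eta=B^{-C_2}$ with $C_2$ large in terms of $C_1$, and take $A$ so large that Proposition \ref{minor} applies to the $\psi'_q$. Then $B$ is bounded in terms of $k$ and $\ee$.

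For large $W$ the first sum is $O(\eta x)$ by Proposition \ref{major}. In the second sum, $f$ contributes $O(\eta x)$ by Proposition \ref{minor}. For $f_W$, discard the integers $n\le\sqrt\eta\,x$ and write
\[
f_W(n)=\sum_{t\le T}\frac{WN}n\1_{n\ge tWN}f(n+tN),\qquad T=\frac{2x}{WN}.
\]
Partial summation bounds the rest of its contribution by
\[
\ll\eta^{-1/2}\,\E_{t\le T}\sum_q\max_I\Big|\sum_{m\in I}f(qm+a_q+tN)\psi'_q(m)\Big|,
\]
the maximum being over progressions $I\subset[x/q]$. Any common prime factor of $q$ and $a_q+tN$ exceeds $W$. So these two numbers are coprime for all but a proportion $O(1/W)$ of the pairs $(q,t)$, and Proposition \ref{minor} applies to the coprime pairs. Altogether $B^{-C_1}\ll\sqrt\eta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{guess}]
Fix $W$. Write $n=n_1n_2$ with $n_1\mid N^\infty$ and $(n_2,N)=1$. Since $\sum1/n_1$ converges, $f$ has mean zero in every class modulo $N$, reduced or not. So $f_W(n)\to0$, and Theorem \ref{below} applies.
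\end{proof}

\section{Power savings in Gowers norms for smooth-supported functions}

From now on $y=x^\delta$. We write $A\lessapprox B$ for $|A|\le y^{O(1)}B$, where the exponent depends only on the order of the Gowers norms involved, and not on $\delta$. Logarithms and divisor functions are $\lessapprox1$.

Let $\beta$ be $1$-bounded, completely multiplicative and supported on $y$-smooth integers. Let $x^{1/2}\le M\le x$ and $\beta_0=\beta\1_{(M/y,M]}$. Fix a smooth $w$ supported on $[-1,1]$ with $\int w=1$. For $R\ge y$ define the major arc model
\[
\beta^\sharp_R(n)=\sum_{r\le R}\ \sum_{\substack{b\bmod r\\ (b,r)=1}}\ \sum_m\beta_0(m)\,e\Big(\frac{b(n-m)}r\Big)\frac Rm\,w\Big(R\log\frac nm\Big).
\]
It is supported on $[M/2y,2M]$.

\begin{proposition}\label{power}
For each $s\ge2$ there is $0<c(s)<1$ such that, for $y\le R\le M^{c(s)}$,
\[
\beta_R^\sharp\lessapprox1\qquad\text{and}\qquad\|\beta_0-\beta_R^\sharp\|_{U^s(2M)}\lessapprox R^{-c(s)}.
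\]
\end{proposition}

\subsection{Properties of the model}
Call a function \emph{$K$-factorable} if it is an integral of Dirichlet convolutions $\beta_1*\beta_2$ against a measure of total mass $\lessapprox1$, where $\beta_1$ and $\beta_2$ are $1$-bounded and supported on $[Ky]$ and $[2M/K]$ respectively. Put $\varpi(n)=\E_{p\sim K}\,p\1_{p\mid n}$.

\begin{lemma}\label{model}
Let $y\le R\le M^{1/20}$ and $1\le K\le M^{1/2}$.
\begin{itemize}
\item[(a)] $\beta_R^\sharp$ is a sum of at most $R^2$ terms $e(bn/r)w_{b/r}(n)$, with $r\le R$, $w_{b/r}\ll1$ and $w_{b/r}'(t)\ll R/t$. In particular $\int_0^1|\widehat{\beta_R^\sharp}|\le R^4$.
\item[(b)] If $\theta=b/r+\xi$ with $r\le R$ and $|\xi|\le R^{1/2}/M$, then $\widehat{\beta_0}(\theta)-\widehat{\beta^\sharp_R}(\theta)\ll MR^{-1/2}$.
\item[(c)] $\beta_0$ is $K$-factorable.
\item[(d)] $\beta_R^\sharp\lessapprox1$. If $K\ge R$ then $\varpi\beta_R^\sharp$ is $K$-factorable, with every $\beta_1$ supported on the primes $p\sim K$.
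\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the definition and partial summation. For (b), write
\[
\widehat{\beta^\sharp_R}(\theta)=\sum_m\beta_0(m)e(-\theta m)\sum_{b'/r'}\sum_n\frac Rm\,w\Big(R\log\frac nm\Big)e\Big(\Big(\frac{b'}{r'}-\theta\Big)(n-m)\Big).
\]
The sum over $n$ is $1+O(R^{-1/2})$ when $b'/r'\equiv b/r$, and $O(R^4/M)$ otherwise.

For (c), multiply the prime factors of $n>K$ in decreasing order until the product first exceeds $K$. This shows that
\begin{equation}\label{split}
\beta(n)=\sum_{p\le y}(\beta_{1,p}*\beta_{2,p})(n)\qquad(n>K),
\end{equation}
where $\beta_{1,p}(\ell)=\beta(\ell)\1_{P^-(\ell)=p}\1_{K<\ell\le Kp}$ and $\beta_{2,p}(m)=\beta(m)\1_{P^+(m)\le p}$. Also, for any interval $I\subset[1,M]$, smoothing between consecutive integers gives
\begin{equation}\label{perron}
\1_I(n)=\int n^{i\xi}\nu_I(\xi)\,d\xi\quad(n\ge1),\qquad\nu_I(\xi)\ll\min\Big(\log M,\frac1{|\xi|},\frac M{\xi^2}\Big).
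\end{equation}
Together these prove (c).

For (d), let $G(n,\psi)=\sum_{b\bmod r}\psi(b)e(bn/r)$. The sum over $b$ in the definition of $\beta^\sharp_R$ equals $\varphi(r)^{-1}\sum_{\psi\bmod r}G(n,\psi)\overline{G(m,\psi)}$. If $\psi$ is induced by the primitive character $\chi$ modulo $r_\chi$, and $r=r_\chi j$, then \cite[Lemma 3.1.3]{Mi}
\[
G(n,\psi)=\tau(\chi)\sum_{d\mid(n,j)}d\,\mu(j/d)\chi(j/d)\overline\chi(n/d),\qquad|\tau(\chi)|=r_\chi^{1/2}.
\]
Put $\widetilde w(t)=\int w(v)e^{-itv}dv$. Fourier inversion gives $\beta^\sharp_R=\sum_\chi\int b_{\chi,t}\,dt$, where
\[
b_{\chi,t}(n)=\frac{\widetilde w(t/R)}{2\pi}\,n^{it}\sum_{j\le R/r_\chi}\frac{G(n,\psi)}{\varphi(r_\chi j)}\sum_m\frac{\beta_0(m)\overline{G(m,\psi)}}{m^{1+it}}.
\]
For primes $p>R$ we have $b_{\chi,t}(pn)=\overline\chi(p)p^{it}b_{\chi,t}(n)$. So (d) follows once we prove that
\begin{equation}\label{l1}
\sum_\chi\int\max_{n\le2M}|b_{\chi,t}(n)|\,dt\lessapprox1.
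\end{equation}

Let $S(\chi,t)$ be the maximum of $|\sum_{m\in I}\beta(m)\chi(m)m^{-1-it}|$ over intervals $I\subset(M/yR,M]$. By the formula for $G$ and complete multiplicativity,
\[
b_{\chi,t}(n)\lessapprox|\widetilde w(t/R)|\,S(\chi,t)\sum_{j\le R}\frac{(n,j)}j\lessapprox|\widetilde w(t/R)|\,S(\chi,t).
\]
Use \eqref{split} with $K=M^{1/2}$, and \eqref{perron}, whose majorant does not depend on $I$. This bounds $S(\chi,t)$ by an integral, of mass $\lessapprox1$, of products of two sums $|\sum_{R^3<m\le M}c_m\chi(m)m^{-1-it}|$ with $|c_m|\le1$. By Gallagher's large sieve \cite{Ga}, the square of such a sum, summed over $\chi$ and integrated over any interval of length $R$, is
\[
\ll\sum_{R^3<m\le M}\frac{R^3+m}{m^2}\ll\log M.
\]
Now \eqref{l1} follows from Cauchy--Schwarz and the decay of $\widetilde w$.
\end{proof}

The weight $\varpi$ costs almost nothing. If $K$ is at most a small power of $M$, then
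\[
\|\varpi-1\|_{U^s(2M)}^{2^s}\ll K^{-1/2}.
\]
To see this, expand the norm with one prime at each vertex. Replace each periodic average by a complete one, with error $K^{O(1)}/M$, and factor by the Chinese remainder theorem. A prime that occurs once gives the factor $0$. A prime that occurs $j\ge2$ times gives $O(K^{j-2})$, because any two vertices are independent modulo $p$. Such a coincidence has probability $O((\log K/K)^{j-1})$, and the bound follows.

With Lemma \ref{model}(a) we conclude that, if $K$ is a large enough fixed power of $R$,
\begin{equation}\label{varpi}
\|(\varpi-1)\beta^\sharp_{R'}\|_{U^s(2M)}\le R^{-2}\qquad(y\le R'\le R).
\end{equation}

\subsection{Lowering the degree}

\begin{lemma}\label{lower}
For $s\ge2$ there is $C$ with the following property. Let $\eta<1/2$, $\eta^{-C}\le K\le H^{1/C}$ and $X=KH$. Let $\beta_1,\beta_2,g$ be $1$-bounded and supported on $[K],[H],[X]$, and suppose that
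\[
|\langle\beta_1*\beta_2;g\rangle_s|\ge\eta X^{s+1}.
\]
Then there are $\ell$ in the support of $\beta_1$, and $\theta=b/r+\xi$ with $r\le\eta^{-C}$ and $|\xi|\le\eta^{-C}/X$, such that
\begin{equation}\label{lowered}
\E_{h\in[-H,H]^{s-2}}|\widehat{\partial_{\ell h}g}(\theta)|^2\ge\eta^CX^2.
\end{equation}
\end{lemma}

When $s=2$ the left side means $|\widehat g(\theta)|^2$. The idea is that the frequency of $\partial_{\ell h}g$ must behave both like a polynomial in $\ell$ and like a multiple of $1/\ell$.

\begin{proof}
Again ``many'' means a proportion at least $\eta^{O(1)}$.

\emph{Step 1: finding frequencies.} For many $\ell\in[\eta K/4,K]$ in the support of $\beta_1$,
\[
\Big|\sum_m\beta_2(m)\sum_{z\in\Z^s}\prod_{\omega\ne0}\mathcal C^{|\omega|}g(\ell m+\omega\cdot z)\Big|\gg\eta HX^s.
\]
Replace $m$ by $m+u_1+\dots+u_{s-2}$, and $z_i$ by $z_i-\ell u_i$ for $i\le s-2$, and average over $u\in[H]^{s-2}$. The other variables still satisfy $m\ll H$ and $z_i\ll X$. A factor with $\omega_i=1$ does not depend on $u_i$. So \eqref{box} and H\"older's inequality show that, for many $h\in[-H,H]^{s-2}$, the functions $B=\partial_h\beta_2$ and $F=\partial_{\ell h}g$ satisfy
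\[
\Big|\sum_{m,a,b}B(m)\overline{F(\ell m+a)F(\ell m+b)}F(\ell m+a+b)\Big|\ge\eta^{O(1)}HX^2.
\]
The sum equals $\int_0^1\widehat B(\ell\theta)\overline{\widehat F(\theta)}|\widehat F(\theta)|^2d\theta$. By Parseval there is $\theta_\ell$ with
\begin{equation}\label{freq}
|\widehat{\partial_h\beta_2}(\ell\theta_\ell)|\ge\eta^{O(1)}H,\qquad|\widehat{\partial_{\ell h}g}(\theta_\ell)|\ge\eta^{O(1)}X.
\end{equation}
For many $h$ this holds for many $\ell$. Fix such an $h$. By the large sieve, the points $\ell\theta_\ell$ lie in $\eta^{-O(1)}$ arcs of length $1/H$. So there are $\sigma$ and a set $\mathcal A$ of many $\ell$ with
\begin{equation}\label{recip}
\|\ell\theta_\ell-\sigma\|\le1/H\qquad(\ell\in\mathcal A).
\end{equation}

\emph{Step 2: polynomial behaviour.} We adapt Gowers's argument \cite{Go} for finding additive quadruples. By \eqref{freq} there are $1$-bounded $c_\ell$, supported on $\mathcal A$, with
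\[
\sum_{\ell,n}c_\ell\,e(-\theta_\ell n)\prod_{\omega\in\{0,1\}^{s-2}}\mathcal C^{|\omega|}g(n+\ell\,\omega\cdot h)\ge\eta^{O(1)}KX.
\]
Put $J=2^{s-2}$. Replace $\ell$ by $\ell+\sum_\omega u_\omega$ and $n$ by $n-\sum_\omega(\omega\cdot h)u_\omega$, and average over $u\in[K]^J$. The factor indexed by $\omega$ does not depend on $u_\omega$, so \eqref{box} removes every copy of $g$. What remains of the sum over $|n|\ll X$ is a geometric series. Hence, for many $(\ell,v)\in[K]\times[-K,K]^J$, all the numbers $\ell_\tau=\ell+\tau\cdot v$ with $\tau\in\{0,1\}^J$ lie in $\mathcal A$, and
\begin{equation}\label{cube}
\Big\|\sum_\tau(-1)^{|\tau|}\theta_{\ell_\tau}\Big\|\le\eta^{-O(1)}/X.
\end{equation}
After discarding a small proportion of these cubes, we may assume that $|v_i|\ge\eta^{O(1)}K$ for all $i$, and that $(\ell,\ell_\tau)\le\eta^{-O(1)}$ for all $\tau\ne0$.

\emph{Step 3: comparing the two.} Define the integer polynomial $\mathcal N$ by
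\[
\sum_\tau\frac{(-1)^{|\tau|}}{\ell_\tau}=\frac{\mathcal N(\ell,v)}{\prod_\tau\ell_\tau}.
\]
The left side is a $J$th difference of $1/\ell$. On our cubes its absolute value is therefore at least $K^{-J-1}\prod|v_i|\ge\eta^{O(1)}/K$.

Multiplying \eqref{cube} by $\prod\ell_\tau$ and using \eqref{recip} gives $\|\mathcal N\sigma\|\le K^{O(1)}/H$. So $\sigma=b/r+\xi$ with $(b,r)=1$, $r\le K^{O(1)}$ and $|\xi|\le K^{O(1)}/H$. By \eqref{recip}, for $\ell\in\mathcal A$ we can write
\[
\theta_\ell=\rho_\ell+\xi/\ell+O(1/\eta X),\qquad\text{where }\ell\rho_\ell\equiv b/r\pmod1.
\]
On each cube, $\sum_\tau(-1)^{|\tau|}\rho_{\ell_\tau}$ has denominator $K^{O(1)}$ and lies within $K^{O(1)}/H$ of an integer. Since $H\ge K^C$, it is an integer. This has three consequences.

First, \eqref{cube} and our lower bound for the $J$th difference give $|\xi|\le\eta^{-O(1)}/H$.

Second, $r\mid\mathcal N(\ell,v)$ for many $(\ell,v)$, and this forces $r\le\eta^{-O(1)}$. Indeed, let $D$ be the degree of $\mathcal N$ in its last variable. For many values of the other variables, there are $D+1$ solutions in an interval of length $\eta^{-O(1)}$. By Lagrange interpolation, $r$ divides the leading coefficient times their Vandermonde determinant. Pigeonhole on the determinant and repeat with the leading coefficient, until a nonzero constant is reached.

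Third, the denominator of $r\rho_\ell$ divides both $\ell$ and $\prod_{\tau\ne0}\ell_\tau$. So it is at most $\eta^{-O(1)}$.

Thus, for many pairs $(\ell,h)$, the frequency $\theta_\ell$ is within $\eta^{-O(1)}/X$ of a rational with denominator $\eta^{-O(1)}$. We can move it to one of $\eta^{-O(1)}$ fixed points while keeping the second bound in \eqref{freq}. Pigeonholing on this point and on $\ell$ gives \eqref{lowered}.
\end{proof}

\subsection{Proof of Proposition \ref{power}}
The first bound is Lemma \ref{model}(d). So we may assume that $R$ exceeds a large power of $y$. We use induction on $s$, and all norms are taken on $[2M]$. Lemma \ref{lower} is applied with $Ky$ in place of $K$ and with $H=2M/K$, after dividing the functions by $y^{O(1)}$.

Let $s=2$ and $g=\beta_0-\beta_R^\sharp$, and suppose that $\eta=\|g\|_{U^2}\ge1/R$. Take $K$ to be a large power of $R$. By \eqref{varpi}, $|\langle\beta_0-\varpi\beta_R^\sharp;g\rangle_2|\gg\eta^4M^3$. Both $\beta_0$ and $\varpi\beta_R^\sharp$ are $K$-factorable. So Lemma \ref{lower} gives $|\widehat g(b/r+\xi)|\ge(\eta/y^{O(1)})^{O(1)}M$ for some $r$ and $\xi$ with $r,M|\xi|\lessapprox\eta^{-O(1)}$. By Lemma \ref{model}(b), this forces $\eta\lessapprox R^{-c}$.

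Now let $s\ge3$. We use two consequences of the Gowers--Cauchy--Schwarz inequality, valid for all $\theta$ and all $1$-bounded $g$ supported on $[2M]$:
\begin{equation}\label{gcs}
\sum_{h\in\Z^{s-2}}|\widehat{\partial_hg}(\theta)|^2\le\|g\|_{s-1}^{2^{s-1}},\qquad\langle e(\theta\cdot);g\rangle_s\ll M^{s+1}\|g\|_{U^{s-1}}.
\end{equation}
For the first, expand the square and absorb the phase into two vertices. For the second, fix $h_1$. Put $R_0=R^{c'}$, where $c'$ is small in terms of $s$ and $c(s-1)$.

We first show that $g'=\beta^\sharp_R-\beta^\sharp_{R_0}$ satisfies
\begin{equation}\label{middle}
\|g'\|_{U^s}\lessapprox R_0^{-c}
\end{equation}
for some $c>0$. Suppose that $\eta=\|g'\|_{U^s}\ge1/R$, and again take $K$ to be a large power of $R$. By \eqref{varpi} and Lemmas \ref{model}(d) and \ref{lower}, we get \eqref{lowered} for $g'$, up to powers of $y$, with a \emph{prime} $\ell\sim K$.

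By Lemma \ref{model}(a), $M^{-2}|\widehat{\partial_hg'}(\theta)|^2$ is a sum of $R^{O(1)}$ terms. Each is a character in $h$, whose order is $R^{O(1)}$ and coprime to $\ell$, times a function of $h/M$ with Lipschitz norm $R^{O(1)}$. So its average over the multiples of $\ell$ in $[-\ell H,\ell H]^{s-2}$ equals its average over the whole box, up to $R^{O(1)}/H$. By \eqref{gcs} and the induction hypothesis,
\[
\eta^{O(1)}\lessapprox\|g'\|_{U^{s-1}}\lessapprox R_0^{-c(s-1)},
\]
which proves \eqref{middle}.

Finally, for $g=\beta_0-\beta^\sharp_R$ we have
\[
\|g\|_s^{2^s}=\langle\beta_0;g\rangle_s-\langle g';g\rangle_s-\langle\beta^\sharp_{R_0};g\rangle_s.
\]
The second term is $\lessapprox R_0^{-c}M^{s+1}$ by \eqref{middle}. The third is $\lessapprox R_0^4R^{-c(s-1)}M^{s+1}$ by Lemma \ref{model}(a), \eqref{gcs} and the induction hypothesis.

For the first term we use that $\beta_0$ is $R_0$-factorable. Unless the term is $\lessapprox R_0^{-1/C}M^{s+1}$, Lemma \ref{lower} applies. Extend the sum in \eqref{lowered} from the points $\ell h$ to all of $\Z^{s-2}$, by positivity. Then \eqref{gcs} gives $\|g\|_{U^{s-1}}\ge R_0^{-O(1)}$. For small $c'$ this contradicts the induction hypothesis. \qed

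\section{Very short progressions}

Let $s=3\cdot2^k+1$, and take $c=c(s)$ from Proposition \ref{power}. Put
\[
\kappa_1=\min(c/2,\,2^{-k}/1000),\qquad R=x^{\kappa_1},\qquad\kappa=c\kappa_1/10,\qquad V_0=x^{1/2-\kappa}.
\]
We choose $\delta$ sufficiently small in terms of $k$ and $\kappa$. Suppose that
\[
x^{1/2-\delta}\le Q\le x^{1/2+\delta},\qquad V_0\le V\le V_0y,\qquad M=2x/V,\qquad L=M/Q.
\]
Then $x^{\kappa/2}\le L\le x^{2\kappa}$ and $L^4\le R^c$. For $g$ supported on $[2M]$, put
\[
\Phi_g(q,b)=L^{-k-1}\|g(q\cdot+b)\|_k^{2^k}.
\]
This is nonnegative and depends only on $b$ modulo $q$. Also $\Phi_{g\pm g'}\ll\Phi_g+\Phi_{g'}$. With $\beta$ as in the last section, define
\[
g=(\beta-\beta_W)\1_{(M/y,M]},\qquad g_1=\beta_0-\beta^\sharp_R,\qquad g_2=g-g_1.
\]

\begin{proposition}\label{key}
Fix $0<\vartheta<10^{-3}$ and $\ee'>0$. If $W\ge W_0(k,\vartheta,\ee')$ then
\[
\sum_{q\sim Q}\max_{(a,q)=1}\sum_{\substack{v\sim V,\ (v,q)=1\\ P^-(v)>x^\vartheta}}\Phi_g(q,a\bar v)\le\ee'\frac{QV}{\log x}.
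\]
\end{proposition}

\subsection{Moments over all classes}

\begin{lemma}\label{third}
We have $\sum_{q\sim Q}\sum_{b\bmod q}\Phi_{g_1}(q,b)^3\lessapprox Q^2/L^2$.
\end{lemma}

\begin{proof}
By positivity we may sum over $0\le b<2Q$. Since $g_1$ is supported on $[M/2y,2M]$, a nonzero value $g_1(b+qt)$ has $t\in[2L]$. Expanding gives $L^{-3k-3}$ times a sum, over triples of $k$-dimensional cubes in $[2L]$, of
\begin{equation}\label{pattern}
\sum_{q\sim Q}\ \sum_{0\le b<2Q}\ \prod_tg_1(b+qt).
\end{equation}
Here $t$ runs over the $3\cdot2^k$ vertices, and half of the factors are conjugated.

Suppose that some value of $t$ occurs just once. Work modulo a prime $p\asymp M$, large enough to prevent wrap-around. The forms $b$, $q$ and the distinct $b+qt$ are pairwise independent, and there are at most $s+1$ of them. By the generalized von Neumann theorem and Proposition \ref{power}, the sum \eqref{pattern} is
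\[
\lessapprox M^2\|g_1\|_{U^s(2M)}\lessapprox Q^2L^2R^{-c}\le Q^2/L^2.
\]

Otherwise the base vertex of each cube equals another vertex. The linear equation given by the first cube involves at most two cubes, and the base vertex of a cube not involved gives an independent equation. So there are $O(L^{3k+1})$ such triples, and each contributes $\lessapprox Q^2$.
\end{proof}

\begin{lemma}\label{mean}
For any $\ee'>0$ and $W\ge W_0(k,\ee')$, we have $\sum_{q\sim Q}\sum_{b\bmod q}\Phi_g(q,b)\le\ee'Q^2$.
\end{lemma}

\begin{proof}
With $p$ as above, the sum is
\[
\ll Q^2\,\E_{h\in[-L,L]^k}\big|\E_{q\sim Q}\E_{n\bmod p}\,\partial_{qh}g(n)\big|.
\]
Fix a small $\eta_1>0$. Replace $q$ by $q+\sum_{\omega\ne0}u_\omega$ and $n$ by $n-\sum_{\omega\ne0}(\omega\cdot h)u_\omega$, and average over $|u_\omega|\le\eta_1Q$. By \eqref{box}, the inner average is $\ll\|g\|_{(P_{h,\omega})_{\omega\ne0}}+\eta_1$, where $P_{h,\omega}=\{(\omega\cdot h)j:|j|\le\eta_1Q\}$. By Lemma \ref{concat} it is enough to show, for each fixed $\eta$, that the norm attached to the $D=(2^k-1)^2$ multisets $\eta P_{h,\omega}+\eta P_{h',\omega'}$ is small on average over $h,h'$.

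Outside a proportion $O(1/G)$ of the pairs $(h,h')$, all the numbers $a=\omega\cdot h$ and $a'=\omega'\cdot h'$ satisfy $|a|\ge L/G$ and $(a,a')\le G$. Since $L\le Q$, an integer then has $O(G^2Q/L)$ representations $aj+a'j'$ with $|j|,|j'|\le Q$. So each multiset has density $O_{G,\eta,\eta_1}(1)$ with respect to uniform measure modulo $p$. The $2^D$th power of the norm is therefore
\[
\ll_{G,\eta,\eta_1}\E_{z\in(\Z/p\Z)^D}|\E_n\partial_zg(n)|\ll\|g\|_{U^{D+1}(M)}^{2^D}.
\]
By Theorem \ref{below} with $q=1$, this is as small as we please for large $W$.
\end{proof}

\subsection{Passing to the classes $a\bar v$}

\begin{proof}[Proof of Proposition \ref{key}]
We use $\Phi_g\ll\Phi_{g_1}+\Phi_{g_2}$. Since $V<Q$, the classes $a\bar v$ are distinct. By H\"older's inequality and Lemma \ref{third}, $g_1$ contributes
\begin{equation}\label{gain}
\lessapprox(QV)^{2/3}\Big(\frac{Q^2}{L^2}\Big)^{1/3}=QV\Big(\frac{Q^2}{2xL}\Big)^{1/3}\lessapprox QVL^{-1/3}.
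\end{equation}
This saves a power of $x$, because $\delta$ is much smaller than $\kappa$. It is the step at which we pass $x^{1/2}$.

Next, $g_2=\beta_R^\sharp-\beta_W\1_{(M/y,M]}$. The second function has variation $O_W(\log x)$ on each class modulo $N$. So $\int_0^1|\widehat{g_2}|\le2R^4$, by Lemma \ref{model}(a). Insert the Fourier integral of $g_2$ at each vertex in the definition of $\Phi_{g_2}(q,b)$, for $0\le b<q$. Then expand each resulting $e(\theta b)$ in additive characters modulo $q$. This shows that the Fourier coefficients of $\Phi_{g_2}(q,\cdot)$ on $\Z/q\Z$ have absolute sum $\ll R^{4\cdot2^k}\log q\le x^{1/100}$.

By completion and Weil's bound, uniformly in $j$ and in intervals $I$,
\[
\sum_{v\in I,\ (v,q)=1}e(j\bar v/q)=\frac{|I|}q\sum_{\substack{b\bmod q\\ (b,q)=1}}e(jb/q)+O(q^{1/2+o(1)}).
\]
Majorize the condition $P^-(v)>x^\vartheta$ by an upper bound sieve of level $x^{1/100}$ for the primes $p\le x^\vartheta$ not dividing $q$ \cite[Lemma 6.3]{IK}. Uniformly in $a$, we obtain
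\[
\sum_{\substack{v\sim V,\ (v,q)=1\\ P^-(v)>x^\vartheta}}\Phi_{g_2}(q,a\bar v)\ll\frac V{\vartheta\log x}\cdot\frac1{\varphi(q)}\sum_{b\bmod q}\Phi_{g_2}(q,b)+x^{3/10}.
\]
Now sum over $q$ and use $\Phi_{g_2}\ll\Phi_{g_1}+\Phi_g$. Lemma \ref{third} saves a power of $x$ for $g_1$. For $g$, note that $\Phi_g\ll1$ and $\sum_{q\sim Q}(q/\varphi(q))^2\ll Q$. So Cauchy--Schwarz and Lemma \ref{mean} complete the proof.
\end{proof}

\section{Passing the $x^{1/2}$-barrier}

We now prove Theorem \ref{beyond}. By Theorem \ref{below} we may assume that $Q\ge x^{1/2-\delta}$. If the theorem fails, then \eqref{corr} holds with $h=f-f_W$. Let $0<\vartheta<\delta$ be small in terms of $\ee_1$.

\subsection{Factoring the smooth numbers}
Let $z$ run over the $O(\vartheta^{-2})$ numbers $x^{\vartheta+i\vartheta^2}<y$ with $i\ge0$. Put $\beta^z=f\1_{P^+\le z}$. Let $\alpha^z(v)=f(v)$ if
\[
V_0<v\le V_0P^-(v)\quad\text{and}\quad z<P^-(v)\le zx^{\vartheta^2},
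\]
and let $\alpha^z(v)=0$ otherwise. Put $\widetilde f=\sum_z\alpha^z*\beta^z$.

In any nonzero term of $\widetilde f(n)$, the divisor $v$ is found by multiplying the prime factors of $n$ in decreasing order until the product exceeds $V_0$. So $\widetilde f(n)$ is $f(n)$ or $0$. For $x^{9/10}<n\le3x$ it is $f(n)$, unless
\begin{itemize}
\item[(i)] the $x^\vartheta$-smooth part of $n$ exceeds $x^{1/4}$; or
\item[(ii)] $n$ has two prime factors, counted with multiplicity, in one interval $(z,zx^{\vartheta^2}]$.
\end{itemize}

Each event has probability $O(\vartheta)$ in every reduced class modulo $q$. For (i), the sum of $\log p$ over the prime powers $p^j\mid n$ with $p\le x^\vartheta$ and $p^j\le x^{1/4}$ is at least $\frac15\log x$, while its mean is $O(\vartheta\log x)$. For (ii), the probability is $\ll\sum_{i\ge0}(\vartheta^2/(\vartheta+i\vartheta^2))^2\ll\vartheta$. The same bounds hold in the progressions that define $f_W(n)$, for $n>x^{9/10}$. Hence \eqref{corr} gives
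\begin{equation}\label{corr2}
\sum_{q\sim Q}\Big|\sum_{j\le x/q}(\widetilde f-\widetilde f_W)(qj+a_q)\psi_q(j)\Big|\gg\ee_1^2x.
\end{equation}

Every $v$ here is coprime to $N$. The definition of the local average therefore gives the identity
\begin{gather*}
\widetilde f-\widetilde f_W=\sum_z\big(\alpha^z*(\beta^z-\beta^z_W)+E^z\big),\\
E^z(n)=\sum_v\alpha^z(v)\Big(\1_{v\mid n}-\frac1v\Big)\beta_W^z(n\bar v,n/v),
\end{gather*}
where $\bar v$ in the last formula is the inverse modulo $N$.

\subsection{The bilinear term}
Fix $z$ and a dyadic range $v\sim V$, and take $\beta=\beta^z$ in the last section. Only $(v,q)=1$ occurs. Let $b\equiv a_q\bar v\pmod q$. The integer $v$ contributes at most
\[
\Big|\sum_{i\in I}g(b+qi)\psi_q(j_0+vi)\Big|+O(L/y),
\]
for some interval $I$ and integer $j_0$. The sequence $i\mapsto\psi_q(j_0+vi)$ has the same complexity as $\psi_q$. By the converse to the inverse theorem, for any fixed $\ee_2>0$ this contribution is at most $L(\ee_2+C\Phi_g(q,b))$, where $C=C(k,\ee,\ee_2)$.

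There are $O(V/\vartheta\log x)$ relevant $v\sim V$ and $O(\log x)$ dyadic ranges, and $LQV=2x$. By Proposition \ref{key}, the total contribution to \eqref{corr2} is
\[
\ll\vartheta^{-3}(\ee_2+C\ee')x.
\]
Choosing $\ee_2$, then $\ee'$, then $W$, we make this negligible compared with $\ee_1^2x$.

\subsection{The linear term}
It remains to show that $\sum_{j\le x/q}E^z(qj+a_q)\psi_q(j)=o(x/q)$ for every $q$, with $\vartheta$ and $W$ fixed.

We have $\sum_v|\alpha^z(v)|(\1_{v\mid n}+1/v)\ll_\vartheta1$. So we may discard $n\le x/\log x$. We may also discard the $v$ with $(v,q)>1$, whose reciprocals sum to $o(1)$.

Apply Lemma \ref{nil}(b) with $B_0=\log x$. Subdivide the pieces so that $j$ is fixed modulo $N$ and $n=qj+a_q$ varies by at most $x/(\log x)^2$. This leaves $B^{O(1)}$ progressions $I$, on each of which $\beta^z_W(n\bar v,n/v)$ is a function of $v$ alone, up to $o(1)$. It is enough to show, for any fixed $C$, that
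\begin{equation}\label{typeI}
\sum_{\substack{v\sim V,\ (v,q)=1\\ P^-(v)>x^\vartheta}}\Big|\sum_{j\in I}\Big(\1_{j\equiv j_v\,(v)}-\frac1v\Big)\psi'(j)\Big|\le B^{-C}\frac xq,
\end{equation}
whenever $-v<j_v\le0$ and $\psi'$ is either $1$ or a $B^{-A}$-minor nilsequence of complexity $B^{O(1)}$. Here $A$ may be large in terms of $C$.

Put $J=\lceil x/qV\rceil+1\gg x^{\kappa/2}$. If $\psi'=1$, each inner sum is $O(1)$, since $v$ is coprime to the difference of $I$. This gives \eqref{typeI}.

If $\psi'$ is minor, the term $1/v$ is negligible by total equidistribution. Suppose that \eqref{typeI} fails. Then for $B^{-O(1)}V$ values of $v$, the orbit underlying $\psi'(j_v+vi)$ with $i\in[J]$ is not totally $B^{-O(1)}$-equidistributed. By Lemma \ref{nil}(a) and pigeonholing, one nontrivial horizontal character, with polynomial $\sum_l\alpha_lj^l$, satisfies
\[
\Big\|v^i\sum_{l\ge i}\binom li\alpha_lj_v^{l-i}\Big\|\le B^{O(1)}J^{-i}\qquad(i\ge1)
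\]
for $B^{-O(1)}V$ values of $v$. The downward induction used for \eqref{ind} now needs only Lemma \ref{dio}(a). It gives $1\le r\le B^{O(1)}$ with $\|r\alpha_l\|\le B^{O(1)}(x/q)^{-l}$ for all $l\ge1$. For large $A$ this contradicts the fact that $\psi'$ is minor.

Thus \eqref{corr2} is impossible, and Theorem \ref{beyond} is proved. \qed

\begin{proof}[Deduction of Corollary \ref{smooth}]
For fixed $N$ and any class $c$, the number of $n\le X$ in $S$ with $n\equiv c\pmod N$ is $\rho(u)X/N+o(x)$, uniformly for $X\le3x$. So $f=\1_S$ has $f_W(n)=\rho(u)+o(1)$ for $n\asymp x$, and the first claim follows from Theorem \ref{beyond}. The second follows from the first by the generalized von Neumann theorem.
\end{proof}

\begin{thebibliography}{GTZ}

\bibitem[DGS]{DGS} S. Drappeau, A. Granville and X. Shao, \emph{Smooth-supported multiplicative functions in arithmetic progressions beyond the $x^{1/2}$-barrier}, Mathematika 63 (2017).

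\bibitem[FR]{FR} \'E. Fouvry and M. Radziwi\l\l, \emph{Level of distribution of unbalanced convolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[FH]{FH} N. Frantzikinakis and B. Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. 30 (2017).

\bibitem[Ga]{Ga} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970).

\bibitem[Go]{Go} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).

\bibitem[GS]{GS} A. Granville and X. Shao, \emph{Bombieri--Vinogradov for multiplicative functions, and beyond the $x^{1/2}$-barrier}, Adv. Math. 350 (2019).

\bibitem[Gr]{Gr} B. Green, \emph{A note on multiplicative functions on progressions to large moduli}, Proc. Roy. Soc. Edinburgh Sect. A 148 (2018).

\bibitem[GT1]{GT1} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

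\bibitem[GT2]{GT2} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).

\bibitem[GT3]{GT3} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem[GTZ]{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).

\bibitem[Hua]{Hua} L. K. Hua, \emph{Additive theory of prime numbers}, Amer. Math. Soc., 1965.

\bibitem[Hu]{Hu} S. D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[Ka]{Ka} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986).

\bibitem[Ma]{Ma} J. Maynard, \emph{Primes in arithmetic progressions to large moduli III: Uniform residue classes}, arXiv:2006.08250.

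\bibitem[Mi]{Mi} T. Miyake, \emph{Modular forms}, Springer, 1989.

\bibitem[Pa]{Pa} A. Pascadi, \emph{On the exponents of distribution of primes and smooth numbers}, arXiv:2505.00653.

\bibitem[PP]{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

\bibitem[Sh]{Sh} X. Shao, \emph{Gowers norms of multiplicative functions in progressions on average}, Algebra Number Theory 11 (2017).

\bibitem[ST]{ST} X. Shao and J. Ter\"av\"ainen, \emph{The Bombieri--Vinogradov theorem for nilsequences}, Discrete Anal. 2021:21.

\bibitem[TZ]{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016:13.

\end{thebibliography}

\end{document}
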